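\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\mc}{\mathcal}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Vd}{Vd}

\begin{document}

\title[Bosonic formulas for the open TASEP]{Bosonic formulas for multi-time distributions of the open TASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the joint law, at any number of times, of the entrance and exit currents of the TASEP on a segment with two reservoirs. We compute its limit on the relaxation time scale in the maximal current phase.
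\end{abstract}

\maketitle

\section{Introduction}
Fix an integer $L\ge1$ and two rates $\alpha,\beta>0$. A \emph{state} is a vector $h=(h_0,\dots,h_L)\in\Z^{L+1}$ such that $h_{x-1}-h_x\in\{0,1\}$ for $1\le x\le L$. The site $x$ carries a particle if this difference is $1$. In the totally asymmetric simple exclusion process with open boundaries (the open TASEP), each $h_x$ increases by one, provided the result is a state. The rate is $\alpha$ for $x=0$, $\beta$ for $x=L$, and $1$ otherwise. Thus $h_0$ counts the particles which have entered and $h_L$ counts those which have left. The subject of this paper is the probability
\begin{equation}\label{prob}
\mathsf P=\PP\bigl(h_{b_1}(t_1)\ge n_1,\ \dots,\ h_{b_k}(t_k)\ge n_k\bigr),
\qquad 0\le t_1\le\dots\le t_k,\quad b_r\in\{0,L\}.
\end{equation}
These numbers determine the law of the process $(h_0(t),h_L(t))_{t\ge0}$, and in particular that of the number of particles $h_0(t)-h_L(t)$.

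On a ring, the one-time law on the relaxation scale $t\sim L^{3/2}$ was found in \cite{P1}, \cite{BL1}. The multi-time problem was then solved by Baik and Liu \cite{BL2}; see \cite{BLL} for general initial data and \cite{JR}, \cite{Li} for the line. On a half-line, the transition probabilities are Pfaffians \cite{GMRW}.

With two reservoirs, the stationary state was found in \cite{DEHP}, the large deviations of the current in \cite{LM}, and Bethe equations and eigenvectors in \cite{GE}, \cite{C}, \cite{CN}. For the maximal current phase $\alpha,\beta>1/2$, the spectral gaps are computed in \cite{GP}, and the late time correction to the stationary current fluctuations in \cite{P2}. The counterpart of \cite{BL2} for the segment has remained open. We know of no explicit formula for \eqref{prob} at two or more times, either for finite $L$ or in the limit.

Our argument resembles a scheme used by Jimbo, Miwa and Mukhin \cite{JMM} for characters of coinvariants. They let a transfer matrix act on vectors with exponential components, and write the result as a sum of such vectors, indexed by the vertices of a polygon, with factorized coefficients. Iteration gives a sum over paths in a graph, in which the unwanted terms cancel in pairs. The answer is checked against an equation with a unique solution. Like them, we work with exponential vectors, but we use none of their formulas.

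The probability \eqref{prob} is built from two kinds of operators: the time evolution, and the truncations to the half-spaces $h_b\ge n$. Our exponential vectors $g(\xi)$ are indexed by the vertices $\xi$ of a cube of dimension $L+2$, which depends on a parameter $\zeta$. They are sums over paths in the cube, and a pairwise cancellation shows that they diagonalize the evolution. The main difficulty is the truncation. We show that it takes $g(\xi')$ to a contour integral of a sum of the $g(\xi)$, with completely factorized coefficients. The reason is that these coefficients intertwine two representations of a Clifford algebra.

The answer is given in Theorem \ref{main}, for an arbitrary initial state. It is a $k$-fold contour integral of a sum over the vertices of $k$ cubes. As in \cite{JMM}, the set of terms does not depend on the arguments: $t_r$ and $n_r$ appear only in exponents. In Theorem \ref{limit} and Corollary \ref{fdd} we compute the limit at times of order $L^{3/2}$, for the empty and the stationary initial states. There we assume $1/2<\alpha,\beta\le1$, and we allow the rates to approach $1/2$ at the critical speed $L^{-1/2}$. Heights at interior points are not treated.

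Several ingredients come from earlier work. After a change of variable, our polynomial $P_\zeta$ gives the Bethe equations of \cite{CN}. The operators $D_f$ are a finite rank version of the neutral fermions of \cite{DJKM}. The way they depend on the label of a particle goes back to Sch\"utz \cite{S}, see also \cite{GMRW}. The nested contours and the plan of the asymptotic analysis are modelled on \cite{BL2}.

\section{The backward equation}
Put $u=2\alpha-1$, $v=2\beta-1$ and $N=L+2$. We assume $uv\ne0$. Since $\mathsf P$ is continuous in the rates, the excluded cases are limits of the others. For $\xi\in\C^N$ let $Q_\xi(s)=\prod_j(s+\xi_j)$. We write $Q$ when $\xi$ is understood. Set
\[
a=(u,v,1,\dots,1),\qquad W=Q_a,\qquad P_\zeta(s)=W(s)W(-s)-\zeta s^2 .
\]
For real $p$ we have $|W(\ii p)|^2\ge u^2v^2(1+Lp^2)$. Hence, in the disc $|\zeta|<Lu^2v^2$, the polynomial $P_\zeta$ has no zeros on the imaginary axis. Let $\rho=(\rho_1,\dots,\rho_N)$ be its zeros with positive real part. Their order plays no role. By continuity, $\prod\rho_j=|uv|$.

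A point $\zeta\ne0$ of the disc is called \emph{regular} if the $\rho_j$ are distinct. Only finitely many points are not regular. For regular $\zeta$ and $S\subset\{\rho_1,\dots,\rho_N\}$, let $\rho_S$ be obtained from $\rho$ by changing the signs of the elements of $S$. The $2^N$ points $\rho_S$ form the \emph{cube} $X_\zeta$. Its edges are the maps $\sigma_j$ which change the sign of one coordinate $\xi_j$. On $X_\zeta$ we have
\begin{equation}\label{bethe}
Q(s)Q(-s)=P_\zeta(s),\qquad Q(1)Q(-1)=-\zeta,\qquad \epsilon:=Q(0)/uv=\pm1 .
\end{equation}
Let $X_\zeta^\pm$ be the subset where $\epsilon=\pm1$. We write $X$ and $X^\pm$ for the unions over all regular $\zeta$. The point $a$ is a limit of points of $X^+_\zeta$ as $\zeta\to0$. Define
\[
\Lambda(\xi)=\frac14\sum_j(\xi_j-a_j),\qquad y(\xi)=\frac{Q_\xi(1)}{W(1)} .
\]
For example, if $L=1$ then $y=(\Lambda+\alpha)(\Lambda+\beta)/\alpha\beta$ on $X^+$.

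Let $\mc L$ be the generator of the process. For $\xi\in X^+$ consider the system
\begin{equation}\label{eigen}
\mc Lg=\Lambda g,\qquad g_{h+(1,\dots,1)}=y\,g_h
\end{equation}
for a vector $g=(g_h)$ indexed by states.

\begin{lemma}\label{evol}
A solution of \eqref{eigen} satisfies $\EE\bigl(g_{h(t)}\mid h(0)=h\bigr)=e^{t\Lambda}g_h$.
\end{lemma}
\begin{proof}
The expectation exists, since the number of jumps is dominated by a Poisson variable. Both sides satisfy the backward equation and the second relation in \eqref{eigen}. So they solve the same system of $2^L$ linear differential equations with the same initial data.
\end{proof}

\section{The edge operators}
Let $f$ be a rational function with no poles outside $0,\pm1,\infty$. We define an operator on functions on $X_\zeta$ by
\[
(D_fF)(\xi)=\sum_{j=1}^N\frac{f(\xi_j)}{\prod_{i\ne j}(\xi_i-\xi_j)}\,F(\sigma_j\xi).
\]
It depends only on $f$ modulo $P_\zeta$. If $f$ is a Laurent polynomial, the same formula preserves symmetric Laurent polynomials in $\xi$. By the residue theorem,
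\begin{equation}\label{vac}
D_f1=\sum_{s=0,\pm1,\infty}\Res\frac{f(s)\,ds}{Q(-s)} .
\end{equation}
With $\theta(s)=(1+s)/(1-s)$ we have
\begin{equation}\label{comm}
\Lambda D_f=D_f\Lambda+D_{sf/2},\qquad yD_f=D_{\theta f}\,y .
\end{equation}

\begin{lemma}\label{cliff}
{\rm(i)} We have
\[
D_fD_g+D_gD_f=-2\sum_{P_\zeta(s)=0}\Res\frac{sf(s)g(-s)\,ds}{P_\zeta(s)} .
\]
In particular, $D_f$ and $D_g$ anticommute if $sf(s)g(-s)$ is congruent modulo $P_\zeta$ to a polynomial of degree at most $2N-2$.

{\rm(ii)} A function on $X_\zeta$ is killed by $D_p$ for all polynomials $p$ of degree at most $L$ if and only if it is constant on each of $X_\zeta^\pm$.
\end{lemma}
\begin{proof}
(i) For $j\ne l$, the coefficient of $f(\xi_j)g(\xi_l)F(\sigma_j\sigma_l\xi)$ in $D_fD_gF$ is antisymmetric in $j,l$. Hence, in the anticommutator, the two paths around a square face cancel. The paths which return to $\xi$ give the residues at $\pm\xi_j$.

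(ii) At each $\xi$ we have $N-1$ independent linear conditions on the $N$ numbers $F(\sigma_j\xi)$. By \eqref{vac}, they hold when these numbers are equal.
\end{proof}

Set
\[
f_{i,x}(s)=-\frac{(s+u)W(-s)}{4\alpha s}\,\bigl(-\theta(s)\bigr)^i\Bigl(\frac{1+s}2\Bigr)^{x-1},
\qquad D_{i,x}=D_{f_{i,x}} .
\]
For a state $h$ with particles at $x_1>\dots>x_m$ define
\begin{equation}\label{g}
g_h=y^{h_L}D_{1,x_1}D_{2,x_2}\cdots D_{m,x_m}1 .
\end{equation}

\begin{lemma}\label{eig}
For $\xi\in X^+$ the vector $g(\xi)$ solves \eqref{eigen}. Moreover, $g_h(a)=1$ for all $h$.
\end{lemma}
\begin{proof}
We may take $h_L=0$. The definition and \eqref{comm} give
\begin{gather}
D_{i,x+1}-D_{i,x}=D_{i-1,x+1},\qquad D_{i,x}\,y=-yD_{i-1,x},\label{r1}\\
\bigl(\Lambda+\tfrac{i-1}2\bigr)D_{i,x}=D_{i,x}\bigl(\Lambda+\tfrac i2\bigr)+D_{i,x+1}-D_{i,x}.\label{r2}
\end{gather}
Modulo $P_\zeta$, the function $sf_{i,x}(s)f_{j,x'}(-s)$ is a multiple of
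\[
s(u^2-s^2)(1+s)^{x-1+i-j}(1-s)^{x'-1+j-i}.
\]
Therefore
\begin{equation}\label{r3}
D_{i,x}D_{j,x'}=-D_{j,x'}D_{i,x}\qquad(0\le j-i<x\le L+1,\quad 1\le x'\le L).
\end{equation}
At infinity, $W(-s)/Q(-s)=1+4\Lambda/s+\cdots$. So, at the points where $\epsilon=(-1)^m$, formula \eqref{vac} gives
\begin{equation}\label{r4}
\alpha D_{m,1}1=\Lambda+\tfrac m2\quad(0\le m\le L),\qquad D_{m+1,0}1=1\quad(0\le m<L).
\end{equation}
By \eqref{r2} and \eqref{r4}, on $X^+$ we have
\[
\Lambda g_h=\sum_{i=1}^mD_{1,x_1}\cdots(D_{i,x_i+1}-D_{i,x_i})\cdots D_{m,x_m}1
+\alpha D_{1,x_1}\cdots D_{m,x_m}D_{m,1}1 .
\]

We compare this with $(\mc Lg)_h$. If particle $i$ can jump inside the segment, the $i$-th term is the corresponding term of the generator. If it is blocked, then $x_{i-1}=x_i+1$, and by \eqref{r1} the term contains $D_{i-1,x_{i-1}}^2=0$. In the same way the last term vanishes if site $1$ is occupied. If site $1$ is empty, then $D_{m,1}1=D_{m+1,1}1-1$, and we get the entrance term.

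It remains to treat $i=1$, $x_1=L$. We have $D_{1,L+1}-D_{1,L}=D_e-\beta D_{1,L}$, where
\begin{equation}\label{e}
e=\frac{s+v}2f_{1,L}=\frac{\beta\,W(s)W(-s)}{W(1)\,s(1-s)}\equiv\frac{\beta\zeta s}{W(1)(1-s)} .
\end{equation}
By \eqref{vac} and \eqref{bethe}, $D_e1=\beta y$. Move $D_e$ to the right by \eqref{r3}, and then move $y$ to the left by \eqref{r1}. The signs cancel, and we obtain $\beta yD_{1,x_2}\cdots D_{m-1,x_m}1-\beta g_h$. This is the exit term.

Finally let $\xi\to a$. Then $y\to1$ and $\Lambda\to0$, so $g(a)$ is a harmonic function of an irreducible finite chain. It equals $1$ on the empty configuration, hence everywhere.
\end{proof}

\section{Connection between two cubes}
Let $\zeta\ne\zeta'$ be regular, with zeros $\rho$ and $\rho'$. Put
\[
\Pi(\xi)=\prod_{i<j}(\xi_i+\xi_j),\qquad \Vd(\xi)=\prod_{i<j}(\xi_j-\xi_i),\qquad
\mu_0=\prod_{i,j=1}^N\frac{(\rho_i+\rho'_j)^{1/2}}{(\rho_i+\rho_j)^{1/2}},
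\]
with principal square roots. The product $\Pi\cdot\Vd$ is constant on a cube. If $m=|S|$ and $m'=|S'|$ have the same parity, define
\begin{multline}\label{mu}
\mu(\rho'_{S'},\rho_S)=\mu_0\,(-1)^{m(m-1)/2}(\zeta-\zeta')^{(m+m')/2}\,\frac{\Pi(\rho)}{\Pi(\rho_S)}\\
\times\prod_{s\in S}\frac{s}{Q_{\rho'}(s)}\ \prod_{s'\in S'}\frac{s'}{Q_\rho(s')}\ \prod_{s\in S,\,s'\in S'}\frac{s'+s}{s'-s}.
\end{multline}
For opposite parities put $\mu=0$. The formula
\[
(MF)(\xi')=\sum_{\xi\in X_\zeta}\mu(\xi',\xi)F(\xi)
\]
defines a map from functions on $X^\pm_\zeta$ to functions on $X^\pm_{\zeta'}$. Let $V$ be the span of $s^{-1},1,s,\dots,s^{2N-3}$, and put $f_*=\theta(s)W(s)W(-s)/s^2$.

\begin{lemma}\label{inter}
We have $MD_f=D_fM$ for $f\in V$ and for $f=f_*$.
\end{lemma}
\begin{proof}
Put $R(\xi',\xi)=\mu(\xi',\xi)\Pi(\xi)$. Take $\xi=\rho_S$ and $\xi'=\rho'_{S'}$ with $m+m'$ odd. Let $B$ be $\Pi(\xi)$ times the right side of \eqref{mu}, with the exponent of $\zeta-\zeta'$ replaced by $(m+m'+1)/2$. Then, for all $j$,
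\[
R(\xi',\sigma_j\xi)=-\frac{B\,\xi_j}{Q_{\xi'}(\xi_j)},\qquad
R(\sigma_j\xi',\xi)=\frac{B\,\xi'_j}{Q_\xi(\xi'_j)} .
\]
If $\sigma_j$ enlarges $S$ or $S'$, this follows from $Q_{\xi'}(s)=Q_{\rho'}(s)\prod_{s'\in S'}\frac{s-s'}{s+s'}$ and the same formula for $Q_\xi$. If it removes an element, use in addition
\[
Q_{\xi'}(\xi_j)Q_{\xi'}(-\xi_j)=(\zeta-\zeta')\xi_j^2,\qquad
Q_{\xi}(\xi'_j)Q_{\xi}(-\xi'_j)=(\zeta'-\zeta)(\xi'_j)^2 .
\]
The $(\xi',\xi)$ entry of $MD_f-D_fM$ is
\[
\frac1{\Pi(\xi)}\sum_j\left(\frac{R(\xi',\sigma_j\xi)f(-\xi_j)}{\prod_{i\ne j}(\xi_i-\xi_j)}
-\frac{R(\sigma_j\xi',\xi)f(\xi'_j)}{\prod_{i\ne j}(\xi'_i-\xi'_j)}\right).
\]
This is $B/\Pi(\xi)$ times the sum of the residues of
\[
\frac{sf(s)\,ds}{Q_\xi(s)Q_{\xi'}(-s)}
\]
at the points $-\xi_j$ and $\xi'_j$. For $f\in V$ there are no other poles. For $f=f_*$ the other poles are $0$ and $\infty$. Their residues are $-1$ and $1$, because $Q_\xi(0)Q_{\xi'}(0)=-u^2v^2$.
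\end{proof}

\begin{lemma}\label{norm}
We have $M1=1$ and $My=y$.
\end{lemma}
\begin{proof}
By Lemmas \ref{inter} and \ref{cliff}(ii), $M1$ is constant on each of $X_{\zeta'}^\pm$. The two constants agree, since $D_{s^{N-1}}1=(-1)^{N-1}$. So it is enough to compute $(M1)(\rho')$.

Choose $\kappa$ with $\kappa^2=\zeta'-\zeta$ and put $c(s)=\kappa s/Q_{\rho'}(s)$. At the zeros of $P_\zeta$ we have $c(s)c(-s)=1$. For a polynomial $p$, let $p^\pm(s)=p(s)\pm c(s)p(-s)$, regarded as a function on these zeros. Set
\[
d_\pm=\frac{\det\bigl[(s^{i-1})^\pm(\rho_j)\bigr]_{i,j=1}^N}{\Vd(\rho)}
=\sum_S\frac{\Pi(\rho)}{\Pi(\rho_S)}\prod_{s\in S}\bigl(\pm c(s)\bigr).
\]
Then $(M1)(\rho')=\mu_0(d_++d_-)/2$.

We have $s\,p^+=(sp)^-$. Also $p^-=0$ for $p=Q_{\rho'}(-s)+\kappa s$, which expresses $(s^N)^-$ through lower powers. These two facts give $d_+\prod\rho_j=d_-Q_{\rho'}(0)$, that is, $d_+=d_-$.

Now consider the determinant of order $2N$ formed by the values of the functions $(s^{i-1})^\pm$ at the points $\pm\rho_j$. Since $p^\pm(-s)=\pm p^\pm(s)/c(s)$, it equals
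\[
\pm2^N\Vd(\rho)^2\,d_+d_-\prod_jc(\rho_j)^{-1}.
\]
On the other hand, it is $\pm2^N$ times the determinant formed by $s^{i-1}$ and $c(s)s^{i-1}$. Multiply these functions by $Q_{\rho'}(s)$. We obtain $2N$ polynomials of degree less than $2N$, whose coefficient matrix has determinant $\pm\kappa^NQ_{\rho'}(0)$. Hence our determinant also equals
\[
\pm2^N\kappa^NQ_{\rho'}(0)\,\frac{\Vd(\rho)^2\prod_{i,j}(\rho_i+\rho_j)}{\prod_j\kappa^2\rho_j^2}.
\]
Comparison gives $(\mu_0d_+)^2=\pm1$. The function $\mu_0(d_++d_-)/2$ is continuous in $\zeta'$ on the whole disc and equals $1$ at $\zeta'=\zeta$. So it is identically $1$.

Finally, $D_{f_*}1=2W(1)y$ by \eqref{vac}, and therefore $My=y$.
\end{proof}

\section{Truncation}
Let $\mc A$ be the unital algebra over $\C$ generated by the $D_f$ with $f\in V$. It acts on functions on $X$. Put $U=\mc A1$. By Lemma \ref{inter}, the anticommutators of these $D_f$ do not depend on $\zeta$. By Lemma \ref{cliff}, $D_1$ anticommutes with all of them, so $D_1U=0$. Since $f_{i,x}\in V$ for $1\le i,x\le L$, we have
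\begin{equation}\label{right}
g_h\in y^{h_L}U .
\end{equation}

\begin{lemma}\label{cut}
We have $MF=F$ for $F\in U+yU$. For $n\in\Z$, $F\in y^nU$ and $\xi'\in X^+_{\zeta'}$,
\begin{equation}\label{proj}
\oint\frac{d\zeta}{2\pi\ii\,(\zeta-\zeta')}\sum_{\xi\in X_\zeta^+}\mu(\xi',\xi)F(\xi)=
\begin{cases}F(\xi')&\text{if }n\ge0,\\0&\text{if }n<0.\end{cases}
\end{equation}
The contour is a circle of regular points with centre $0$ and radius greater than $|\zeta'|$. The formula also holds for $\zeta'=0$, $\xi'=a$.
\end{lemma}
\begin{proof}
The operators $D_1$ and $D_s$ kill $1$. Moving them to the right, we see that $U$ is spanned by the products $D_{f_1}\cdots D_{f_m}1$ in which every $f_i\in V$ has a double zero at $1$. It is also spanned by those in which every $f_i$ vanishes at $-1$. By \eqref{comm},
\[
y^jU\subset\mc A\,y^j\qquad(j=-1,1,2).
\]
With Lemmas \ref{inter} and \ref{norm}, the case $j=1$ proves the first claim.

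The function $se(s)$ is a polynomial of degree $2N-1$. Hence $\beta D_1y=(D_1D_e+D_eD_1)1$ is a constant independent of $\zeta$. In a product $D_{f_1}\cdots D_{f_m}y$ write $f_i=(f_i-f_i(-1))+f_i(-1)$ and move $D_1$ to the right. This shows that $\mc Ay\subset U+yU$.

The function $f=W(s)W(-s)/(s(s^2-1))$ lies in $V$, and $D_f1=-(Q(1)+Q(-1))/2$. By \eqref{bethe} this means that
\[
y-\zeta\,W(1)^{-2}y^{-1}\in U .
\]
Combining these facts we obtain
\begin{equation}\label{rec}
\zeta y^{-1}U\subset U+yU,\qquad y^2U\subset U+yU+\zeta U .
\end{equation}
By induction, any $F\in y^nU$ is a finite sum $\sum_j\zeta^jF_j$ with $F_j\in U+yU$. Here all $j\ge0$ if $n\ge0$, and all $j<0$ if $n<0$. The sum in \eqref{proj} equals $\sum_j\zeta^jF_j(\xi')$, and Cauchy's formula applies. The last claim follows by letting $\xi'\to a$, since \eqref{mu} is continuous in $\xi'$.
\end{proof}

By \eqref{right}, this lemma performs the truncation in $h_L$. For $h_0$ we need an analogue of \eqref{right}. Let $G=g_h$, where $h=(L,L-1,\dots,0)$ is the full state. Put $A(s)=(u+s)(v-s)(1+s)^L$.

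\begin{lemma}\label{left}
The function $G$ has no zeros on $X^+$, and there $g_h/G\in y^{h_0-L}U$ for all $h$. On each $X_\zeta^+$, it is proportional to the function
\[
\Gamma(\rho_S)=\prod_{s\in S}\frac{\kappa s}{A(s)},\qquad\kappa^2=-\zeta .
\]
\end{lemma}
\begin{proof}
Put $c(s)=A(s)/\kappa s$. At the zeros of $P_\zeta$ we have $c(s)c(-s)=1$. Hence $\Gamma D_f=D_{cf}\Gamma$.

We may assume $h_0=L$. If $h_L=n$, there are $m=L-n$ particles. By \eqref{r1}, \eqref{comm} and $D_e1=\beta y$,
\[
g_h=\pm\beta^{-n}D_{n+1,x_1}\cdots D_{L,x_m}\,D_{\theta^{n-1}e}\cdots D_{\theta e}D_e1 .
\]
Since $x_j+n+j-1\ge L$, each of these $L$ functions has the form $A(s)p_i(s)/s$. Here $p_i$ is a polynomial of degree at most $L+1$ which does not depend on $\zeta$. Absorbing the constant, we get
\begin{equation}\label{conj}
g_h=\kappa^L\,\Gamma D_{p_1}\cdots D_{p_L}\Gamma^{-1}.
\end{equation}
For the full state, $p_i$ is a non-zero multiple of $(u-s)(1-s)^{L-i}$.

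For $\deg p\le L$, the operators $D_{A(-s)p/s}=-\kappa\Gamma^{-1}D_p\Gamma$ belong to $\mc A$. They anticommute and have square zero. So they have a common null vector $F_*\ne0$ in $U$. By Lemma \ref{cliff}(ii), $\Gamma F_*$ takes constant values $\lambda_\pm(\zeta)$ on $X_\zeta^\pm$. By \eqref{vac},
\[
0=\kappa\Gamma D_1F_*=D_{A/s}\Gamma F_*=\bigl(\epsilon+(-1)^L\bigr)\lambda_{-\epsilon}.
\]
Thus $F_*$ is supported where $\epsilon=(-1)^L$. It does not vanish identically on any cube, because $MF_*=F_*$. So $\lambda=\lambda_{(-1)^L}\ne0$, and on $X^+$ formula \eqref{conj} becomes
\[
g_h=\kappa^L\lambda^{-1}\Gamma F_h,\qquad F_h=D_{p_1}\cdots D_{p_L}F_*\in U .
\]

For the full state, $F_h$ is killed by $D_1$ and by the $D_{p_i}$, hence by all $D_p$ with $\deg p\le L$. So it is constant on each $X^+_\zeta$. The constant does not depend on $\zeta$, because $M$ fixes $F_h$ and $1$. It is not zero, because $G(a)=1$. All the claims follow.
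\end{proof}

\section{The bosonic formula}
Let $h(0)$ have any law with finite support. In the notation of \eqref{prob}, put
\[
G_0=\EE\,g_{h(0)},\qquad
G_r=\begin{cases}y^{n_r}&\text{if }b_r=L,\\ y^{n_r-L}\,G&\text{if }b_r=0\end{cases}\qquad(1\le r\le k).
\]

\begin{theorem}\label{main}
For all $L\ge1$ and all positive $\alpha,\beta\ne1/2$, the probability \eqref{prob} equals
\begin{equation}\label{maineq}
\oint\!\cdots\!\oint\prod_{r=1}^k\frac{d\zeta_r}{2\pi\ii\,(\zeta_r-\zeta_{r+1})}
\sum_{\xi^1,\dots,\xi^k}\ \prod_{r=1}^k\mu(\xi^{r+1},\xi^r)\,e^{(t_r-t_{r-1})\Lambda(\xi^r)}\,\frac{G_{r-1}(\xi^r)}{G_r(\xi^r)} .
\end{equation}
Here $\xi^r$ runs over $X^+_{\zeta_r}$, and $t_0=0$, $\zeta_{k+1}=0$, $\xi^{k+1}=a$. The contours are circles of regular points with centre $0$ and $|\zeta_1|>\dots>|\zeta_k|$.
\end{theorem}
\begin{proof}
By \eqref{right} and Lemma \ref{left}, on $X^+$ we have $g_h/G_r\in y^nU$ with $n=h_{b_r}-n_r$. So Lemma \ref{cut} gives
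\begin{equation}\label{step}
\mathbf 1(h_{b_r}\ge n_r)\,g_h(\xi')=\oint\frac{d\zeta}{2\pi\ii\,(\zeta-\zeta')}\sum_{\xi\in X^+_\zeta}\mu(\xi',\xi)\frac{G_r(\xi')}{G_r(\xi)}\,g_h(\xi).
\end{equation}
Start from $1=g_{h(t_k)}(a)$ and note that $G_k(a)=1$. For $r=k,\dots,1$ in turn, apply \eqref{step} at time $t_r$, and then use the Markov property and Lemma \ref{evol} to pass to time $t_{r-1}$. Expectations and integrals commute, because $|g_h|\le C^{1+|h_L|}$ on the contours.
\end{proof}

For the empty state $h(0)=0$ we have $G_0=1$. We now show that $G$ factorizes, and that so does $G_0$ for the stationary state. From now on $u,v>0$, so that $X_\zeta^+$ consists of the $\rho_S$ with $|S|$ even.

The function $H=Q_\rho/W$ has no zeros or poles for $\re s\ge0$, and $H(\infty)=1$. By \eqref{bethe} and Cauchy's formula,
\begin{equation}\label{WH}
\log H(s)=\frac1{2\pi}\int_\R\log\Bigl(1+\frac{\zeta p^2}{|W(\ii p)|^2}\Bigr)\frac{dp}{s-\ii p}\qquad(\re s>0).
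\end{equation}
Powers of $H$ are defined by this logarithm. Let $\dot y$ be the derivative of $H(1)=y(\rho)$ at $\zeta=0$. By \eqref{WH}, $\dot y>0$. Put
\[
\Theta_\pm(\rho_S)=\bigl(H(1)^LH(u)H(v)^{\pm1}\bigr)^{1/2}(-\zeta)^{|S|/2}\prod_{s\in S}\frac{s}{(u+s)(v\pm s)(1+s)^L}.
\]
Formula \eqref{mu} makes sense when its second argument is $a$, and gives $\mu(\xi,a)=\Theta_+(\xi)$.

\begin{lemma}\label{stat}
Let $\gamma=\EE\,g_h$, where $h_L=0$ and the particles have the stationary law. On $X^+$ we have
\[
G=\Theta_-,\qquad \gamma=\frac{y-1}{\zeta\,\dot y}\,\Theta_+ .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{left}, the function $I=G^2Q(v)/(y^LQ(u))$ is constant on each $X_\zeta^+$. So it equals its mean over $X_\zeta^+$. Since $1/Q(b)=-Q(-b)/\zeta b^2$ for $b=1,u$, this mean is a Laurent polynomial in $\zeta$. Evaluating at $\rho$, we see that it tends to $W(v)/W(u)$ as $\zeta\to0$.

As $\zeta\to\infty$, the zeros of $P_\zeta$ are $O(|\zeta|^{1/(2L+2)})$. When $\prod\xi_j=uv$, formula \eqref{g} expresses $G$ as a polynomial in $\xi$ of degree at most $L(L+1)/2$. So $G^2=O(|\zeta|^{L/2})$. The coefficients of $Q$ are $O(|\zeta|^{1/2})$, whence $1/Q(b)=O(|\zeta|^{-1/2})$ for $b=1,u$. Thus the mean is bounded, and therefore constant. This determines $G(\rho)$, with the sign fixed by $G(a)=1$. Lemma \ref{left} now gives $G=\Theta_-$.

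Next we claim that, on $X^+$, the $g_h$ with $h_L=0$ span $U$. Give $s^{N-1+x}$ weight $x$ for $1\le x\le L$, and give the other monomials of $V$ weight $0$. The operators of weight $0$ preserve the span of $1$ and $\epsilon$. Reordering the factors shows that, on $X^+$, the space $U$ is spanned by
\[
D_{s^{N-1+x_1}}\cdots D_{s^{N-1+x_m}}1,\qquad L\ge x_1>\dots>x_m\ge1 .
\]
It also shows that $g_h$ is a non-zero multiple of this product plus products of smaller total weight. The claim follows.

Consider $\mc U=\sum_{n\ge0}y^nU$ on $X^+$. The sum is direct by \eqref{proj}. By the claim and Lemma \ref{eig}, $\mc U/(y-1)\mc U$ is a quotient of the space of measures on particle configurations, and $\Lambda$ acts as the generator. Zero is a simple eigenvalue of the generator. Hence the kernel of $\Lambda$ in this quotient is spanned by the class of $\gamma$.

By \eqref{rec}, multiplication by $\zeta y^{-1}$ acts on the quotient, and it preserves this kernel. Evaluation at $a$ shows that it kills the class of $\gamma$. So $\zeta y^{-1}\gamma$ lies in $(y-1)\mc U\cap(U+yU)=(y-1)U$. Therefore $\zeta\gamma/(y-1)\in yU$, and Lemma \ref{cut} gives
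\[
\zeta'\gamma(\xi')=\bigl(y(\xi')-1\bigr)\sum_{|S|\text{ even}}\mu(\xi',\rho_S)\,\frac{\zeta\,\gamma(\rho_S)}{y(\rho_S)-1}
\]
for small regular $\zeta$. Let $\zeta\to0$. The term $S=\emptyset$ of the sum tends to $\Theta_+(\xi')/\dot y$. For $S\ne\emptyset$, the limit of $|y(\rho_S)|$ is less than $1$. Hence the other terms add up to
\[
\frac{\zeta}{\Vd(\rho)}\sum_{S\ne\emptyset}\Vd(\rho_S)\,\Phi_S ,
\]
where the $\Phi_S$ are holomorphic near $(a,0)$ as functions of independent variables $(\rho,\zeta)$. The last sum is antisymmetric under the permutations which fix $a$. So it is divisible by $\Vd(\rho)$, and these terms are $O(\zeta)$.
\end{proof}

\section{The explicit formula in the case $L=\infty$}
Let the rates depend on $L$ so that
\[
\tfrac12<\alpha,\beta\le1,\qquad \sqrt L\,u\to\su\in(0,\infty],\qquad\sqrt L\,v\to\sv\in(0,\infty].
\]
Fixed rates correspond to $\su=\sv=\infty$. The initial state is either empty with $h(0)=0$, or stationary with $h_L(0)=-\lfloor L/2\rfloor$. For $\mathsf b\in\{0,1\}$ put
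\[
\mathsf h_{\mathsf b}(\tau)=L^{-1/2}\bigl(h_{\mathsf bL}(4\tau L^{3/2})+\mathsf bL/2-\tau L^{3/2}\bigr).
\]
For $|z|<1$ and $\re w>0$ define
\begin{gather*}
Z(w)=\Bigl(1-\frac{w^2}{\su^2}\Bigr)\Bigl(1-\frac{w^2}{\sv^2}\Bigr)\frac{e^{-w^2}}{w^2},\qquad
\ell_z(p)=\log\Bigl(1-\frac z{Z(\ii p)}\Bigr),\\
\hat\ell_z(q)=\frac1{2\pi}\int_\R e^{\ii pq}\ell_z(p)\,dp,\qquad
\log H_z(w)=\frac1{2\pi}\int_\R\frac{\ell_z(p)\,dp}{w-\ii p},\qquad H_z(\infty)=1 .
\end{gather*}
Let $\mc S_z$ be the set of finite subsets of even cardinality of $\{w:\re w>0,\ Z(w)=z\}$. For $S=\{w_1,\dots,w_m\}$ put
\begin{gather*}
\Delta(S)=\prod_{i<j}\frac{w_i-w_j}{w_i+w_j},\\
\vartheta_\pm(z,S)=\bigl(H_z(\su)H_z(\sv)^{\pm1}\bigr)^{1/2}(-z)^{|S|/2}\prod_{w\in S}\frac{w\,e^{w^2/2}}{(1+w/\su)(1\pm w/\sv)},\\
E_{\tau,x}(z,S)=\exp\Bigl(\frac1{2\pi}\int_\R(\tau p^2-x)\ell_z(p)\,dp+\sum_{w\in S}\bigl(\tfrac23\tau w^3+2xw\bigr)\Bigr).
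\end{gather*}
The initial state enters through the function
\[
K_0=\frac1{\vartheta_+}\quad\text{(empty)},\qquad
K_0(z,S)=\frac{4\pi\sum_{w\in S}w-\int_\R\ell_z(p)\,dp}{z\int_\R Z(\ii p)^{-1}dp}\quad\text{(stationary)}.
\]
Given $\mathsf b_1,\dots,\mathsf b_k$, put $K_r=1$ if $\mathsf b_r=1$ and $K_r=\vartheta_-$ if $\mathsf b_r=0$. Finally, with $z_0=z_{k+1}=0$ and $S_{k+1}=\emptyset$, put
\begin{multline*}
T_r=\exp\Bigl(\frac12\int_0^\infty q\,\hat\ell_{z_r}(\hat\ell_{z_r}-\hat\ell_{z_{r+1}})\,dq\Bigr)
\bigl((z_r-z_{r-1})(z_r-z_{r+1})\bigr)^{|S_r|/2}\Delta(S_r)^2\\
\times\prod_{w\in S_r}\Biggl(\frac{H_{z_r}(w)^2}{2wZ'(w)H_{z_{r-1}}(w)H_{z_{r+1}}(w)}\prod_{w'\in S_{r+1}}\frac{w'+w}{w'-w}\Biggr).
\end{multline*}

\begin{theorem}\label{limit}
Let $0<\tau_1\le\dots\le\tau_k$ and $x_1,\dots,x_k\in\R$, with $x_r<x_{r-1}$ whenever $\tau_r=\tau_{r-1}$. Put $\tau_0=x_0=0$. Then
\begin{multline}\label{limeq}
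\lim_{L\to\infty}\PP\bigl(\mathsf h_{\mathsf b_r}(\tau_r)\ge x_r,\ 1\le r\le k\bigr)
=\oint\!\cdots\!\oint\prod_{r=1}^k\frac{dz_r}{2\pi\ii\,(z_r-z_{r+1})}\\
\times\sum_{S_1\in\mc S_{z_1},\dots,S_k\in\mc S_{z_k}}\ \prod_{r=1}^kT_r\;E_{\tau_r-\tau_{r-1},\,x_r-x_{r-1}}(z_r,S_r)\,\frac{K_{r-1}(z_r,S_r)}{K_r(z_r,S_r)} .
\end{multline}
The contours are circles $1>|z_1|>\dots>|z_k|>0$ which avoid the finitely many critical values of $Z$. The series converges absolutely and uniformly on them.
\end{theorem}
\begin{proof}
In Theorem \ref{main} take $t_r=4\tau_rL^{3/2}$ and $n_r=\lceil\tau_rL^{3/2}+x_r\sqrt L-\mathsf b_rL/2\rceil$. Substitute $s=w/\sqrt L$ and $\zeta=Lu^2v^2z$. The equation $P_\zeta(s)=0$ becomes $Z_L(w)=z$, where
\[
Z_L(w)=w^{-2}(1-s^2/u^2)(1-s^2/v^2)(1-s^2)^L .
\]
We have $w^2Z_L\to w^2Z$ locally uniformly. Let $\ell^L$, $\hat\ell^L$, $H^L$, $T^L_r$ be defined as above with $Z_L$ in place of $Z$. By \eqref{WH}, $H(s)=H_z^L(w)$.

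\emph{The individual terms.} Write $\xi^r=\rho_{S_r}$. Multiply and divide the summand of \eqref{maineq} by $\mu(\xi^1,a)=\Theta_+(\xi^1)$. We claim that
\begin{equation}\label{chain}
\mu(\xi^1,a)\prod_{r=1}^k\mu(\xi^{r+1},\xi^r)=\prod_{r=1}^kT_r^L .
\end{equation}
For the factors which depend on the sets $S_r$, this follows from \eqref{mu} and
\[
\frac{\Pi(\rho)}{\Pi(\rho_S)}=\Delta(S)^2\prod_{s\in S}\frac{-Q_\rho(s)^2}{2sP_\zeta'(s)},\qquad
P'_\zeta(s)=Lu^2v^2\,s\,wZ_L'(w)\quad(s\in S).
\]
For the factors $\mu_0$, note that $\log H^L_z$ is the Laplace transform of $\hat\ell^L_z$. Frullani's integral then gives $q\,\hat\ell_z^L(q)=\sum_j(e^{-\sqrt La_jq}-e^{-\sqrt L\rho_jq})$ for $q>0$. Therefore
\[
2\log\mu_0=\int_0^\infty q\,\hat\ell_z^L(\hat\ell_z^L-\hat\ell_{z'}^L)\,dq+\sum_j\bigl(\log H^L_{z'}-\log H^L_z\bigr)(\sqrt L\,a_j).
\]
The last sums telescope in \eqref{chain}, which proves the claim.

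Define real powers of $y$ by $\log y(\rho_S)=\log H(1)-\sum_{s\in S}\log\theta(s)$, with the principal value of $\log\theta$. By Lemma \ref{stat}, the remaining factor at $\xi^r$ is
\[
e^{4\tau L^{3/2}\Lambda}\,y^{-\nu}\,K^L_{r-1}/K^L_r,\qquad\nu=\tau L^{3/2}+x\sqrt L+O(1),
\]
where $\tau=\tau_r-\tau_{r-1}$ and $x=x_r-x_{r-1}$. For $r\ge1$, $K^L_r$ is $1$ or $y^{-L/2}\Theta_-$. The function $K_0^L$ is $y^{L/2}/\Theta_+$ or $(y-1)/\zeta\dot y$. By \eqref{WH} at $s=1$ and $s\to\infty$,
\begin{multline}\label{expo}
4\tau L^{3/2}\Lambda-\nu\log y=\frac1{2\pi}\int_\R\frac{\tau p^2-x+o(1)}{1+p^2/L}\,\ell_z^L(p)\,dp\\
+\sum_{s\in S}\Bigl(\tau L^{3/2}\chi(s)+\bigl(x\sqrt L+O(1)\bigr)\log\theta(s)\Bigr),
\end{multline}
where $\chi(s)=\log\theta(s)-2s=\frac23s^3+O(s^5)$.

Since $(1+p^2/L)^L$ increases with $L$, the function $\ell^L_z$ and its derivative are $O((1+p^2)^{-2})$, uniformly for large $L$. So all the integrals above converge to their limits; for the integral over $q$ use Plancherel's theorem. By Hurwitz's theorem, the bounded roots of $Z_L=z$ converge to the roots of $Z=z$, which are simple. For such roots $(1-s^2)^{L/2}\to e^{-w^2/2}$ and
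\[
\sqrt L\,(y-1)\to\frac1{2\pi}\int_\R\ell_z\,dp-2\sum_{w\in S}w,\qquad
\sqrt L\,\zeta\dot y\to-\frac z{2\pi}\int_\R\frac{dp}{Z(\ii p)} .
\]
Hence $K^L_r\to K_r$, and each term with bounded roots tends to the corresponding term of \eqref{limeq}.

\emph{The large roots.} Below, $c,C>0$ do not depend on $L$ or on the points of the contours. By Jensen's formula, the equation $Z_L=z$ has at most $C(1+R^2)$ roots with $|w|\le R$.

Let $w$ be a root with $\re w>0$. Since $u,v\le1$, the inequality $|1-s^2|\ge1$ implies $|1-s^2/u^2|\ge1$ and $|1-s^2/v^2|\ge1$. Therefore
\[
c\,(1+|w|)^{-2}\le|1-s^2|^L\le1+|w|^2 .
\]
It follows that $|s|\le2$ for large $L$. It also follows that, for any $\delta>0$, all roots with $|w|\ge R(\delta)$ satisfy $\bigl|\log|1-s^2|\bigr|\le\delta|s|^2$. For small $\delta$ this implies
\begin{equation}\label{est}
\re s\ge c|s|,\qquad|s-b|\ge c(|s|+b)\quad(0\le b\le1),\qquad\re\chi(s)\le-c|s|^3 .
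\end{equation}
Indeed, for small $|s|$ the argument of $s$ is close to $\pm\pi/4$, and \eqref{est} is clear. For the other $s$, by compactness and symmetry, it suffices to consider the arc $s^2=1-e^{-\ii\varphi}$, $0<\varphi\le\pi$. This arc avoids $[0,1]$ and the imaginary axis. Along it $d\chi=\ii s\,d\varphi$, so $\re\chi$ decreases strictly from $0$.

By \eqref{est}, $c|s|\le\log|\theta(s)|\le C|s|$. We have either $\tau>0$, or $\tau=0$ and $x<0$. So the factor which a root contributes to the exponential of \eqref{expo} is at most $Ce^{-c|w|}$ in modulus. Next,
\[
\frac{wZ_L'(w)}{2Z_L(w)}=\frac{s^2}{s^2-u^2}+\frac{s^2}{s^2-v^2}-1-\frac{w^2}{1-s^2}
\]
has modulus between $c|w|^2$ and $C|w|^2$ within distance $1$ of a large root. Together with the convergence of the bounded roots, this gives
\[
\re w\ge c,\qquad|wZ_L'(w)|\ge c,\qquad|w-w'|\ge c/(1+|w|)
\]
for all roots $w$, $w'$ which belong to different contours. In particular, the contours are regular for large $L$.

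The values $H^L_z(w)^{\pm1}$ are bounded. The factor which a root contributes to $y^{-L/2}\Theta_\pm$ has squared modulus
\[
\Bigl|\frac{(u-s)(v\mp s)}{(u+s)(v\pm s)}\Bigr|,
\]
which is bounded above and below. Also $\sqrt L\,|y-1|\le C(1+\sum_{w\in S}|w|)$.

\emph{Summation.} Put $S_0=\emptyset$. The factors of \eqref{chain} which involve two roots form the product $\pm\prod_{r=0}^k\Delta(S_r\cup-S_{r+1})$. For a set $Y$ of even cardinality, Schur's Pfaffian identity gives
\[
\Delta(Y)^2=\det\Bigl[\frac{w-w'}{w+w'}\Bigr]_{w,w'\in Y}.
\]
In our case the entries are at most $C(1+|w|)^2(1+|w'|)^2$ in modulus. By Hadamard's inequality, a term with $m$ roots in all is at most
\[
C^{m+1}m^{m/2}\prod_we^{-c|w|}.
\]
The sum of $e^{-c|w|}$ over all roots is bounded, and its tails are uniformly small. So the terms with $m$ roots add up to at most $C^{m+1}m^{m/2}/m!$. Likewise, the terms which contain a root with $|w|>R$ have a total which tends to $0$ as $R\to\infty$, uniformly in $L$. The same bounds pass to the limit, and dominated convergence completes the proof.
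\end{proof}

To show that no mass escapes to infinity we use one result from the literature. Put independent exponential weights of rate $1$ on the strip $\{(i,j)\in\Z^2:0\le i-j\le L\}$. Take two points of the strip whose coordinate sums differ by $d$, where $d/L^{3/2}$ stays in a compact subset of $(0,\infty)$. Let $\mc T$ be the largest weight of an up-right path which joins them inside the strip. Then
\begin{equation}\label{lpp}
\lim_{x\to\infty}\ \limsup_{L\to\infty}\ \PP\bigl(\mc T\le2d-x\sqrt L\bigr)=0 .
\end{equation}
This is the estimate for constrained passage times in \cite[Theorem 4.2]{BGZ}, applied to a bounded number of consecutive pieces of the strip.

\begin{corollary}\label{fdd}
For both initial states, the process $(\mathsf h_0(\tau),\mathsf h_1(\tau))_{\tau>0}$ converges in finite-dimensional distributions to an $\R^2$-valued process whose law is determined by \eqref{limeq}. In particular, the rescaled number of particles $\mathsf h_0-\mathsf h_1$ converges in the same sense.
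\end{corollary}
\begin{proof}
After reordering the conditions at equal times, Theorem \ref{limit} applies whenever the $x_r$ are distinct. So it suffices to prove that each $\mathsf h_{\mathsf b}(\tau)$ is tight.

Take $k=1$ in \eqref{limeq}. The term $S=\emptyset$ is holomorphic for $|z|<1$ and equals $1$ at $z=0$, so it contributes $1$. As $z\to0$ we have $\int\ell_z\,dp\to0$, while the real parts of the roots stay bounded away from $0$. Hence, on a small fixed circle, the sum of the other terms tends to $0$ as $x\to-\infty$. This controls the lower tail.

For the empty initial state, the time at which $h_b$ reaches $n$ is the passage time in the strip from $(1,1)$ to $(n+b,n)$, with rates $\alpha$ and $\beta$ on the two edges. Since $\alpha,\beta\le1$, it dominates $\mc T$ with $d=2n+b-2$. So \eqref{lpp} controls the upper tail.

The stationary initial state lies below the full state with the same $h_L$, and the dynamics is monotone. Reflection of $h_x+x/2$ in the midpoint of the segment exchanges $\alpha$ and $\beta$. It takes this full state to the empty one, up to a shift by at most $1/2$. This gives the upper tail in the stationary case.
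\end{proof}

\end{document}
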